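# Anomalous dissipation and spontaneous stochasticity after blowup in the GOY and Sabra models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We follow unforced solutions of the GOY and Sabra shell models through their blowup time and for all later times. We allow any coefficients in the three-dimensional range and assume that the shell ratio is large. The data form an open set in the real subsystem common to the two models, and include a datum supported on two shells.

The equations are regularized by an eddy viscosity at a cutoff that tends to infinity. Every limit conserves energy until the blowup time. From then on it obeys Kolmogorov's law, has a strictly positive dissipation rate, and eventually loses all of its energy. The limit remembers the coefficients of the eddy viscosity. Hence a continuum of dissipative weak solutions branches from the smooth one at the blowup time, and random coefficients give limits that are deterministic before that time and random after it. The proof uses no computer assistance.

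## 1. Introduction

Shell models replace a velocity field by one amplitude $U_n$ for each wavenumber $k_n=\lambda^n$, where $\lambda>1$. The inviscid GOY model [10, 17] is

$$\dot U_n=i\big(k_{n+1}U_{n+2}U_{n+1}-(1-\epsilon)k_nU_{n+1}U_{n-1}-\epsilon k_{n-1}U_{n-1}U_{n-2}\big)^*,\tag{1.1}$$

and the inviscid Sabra model [12] is

$$\dot U_n=i\big(k_{n+1}U_{n+2}U_{n+1}^*-(1-\epsilon)k_nU_{n+1}U_{n-1}^*+\epsilon k_{n-1}U_{n-1}U_{n-2}\big).\tag{1.2}$$

Here $n\ge1$ and $U_{-1}=U_0=0$. The range $0<\epsilon<1$ is the one that imitates three-dimensional flow. Substituting $U=iu$ in (1.1), or $U=-iu$ in (1.2), with $u$ real, gives the same system:

$$\dot u_n=B_n(u):=\epsilon k_{n-1}u_{n-2}u_{n-1}+(1-\epsilon)k_nu_{n-1}u_{n+1}-k_{n+1}u_{n+1}u_{n+2}.\tag{1.3}$$

We work with (1.3), so our results apply to both models.

Constantin, Levant and Titi [8] constructed local strong solutions and global weak solutions. They left open whether strong solutions blow up, whether weak solutions are unique, and when weak solutions dissipate energy. Kim [11] recently proved stable blowup for $(\lambda,\epsilon)=(2,1/2)$ by a computer-assisted argument. That theorem ends at the blowup time, and Kim proposes as the next question whether spontaneous stochasticity appears afterwards.

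There is a detailed prediction for what happens next. Simulating (1.3) at $(2,1/2)$ with nonzero boundary values, Mailybaev [13] found that a Kolmogorov cascade of period three forms at the blowup time. The periodic pattern depends on how the viscosity is sent to zero, so a random viscosity produces a random limit. He later studied the inviscid limit for eddy viscosities, numerically and by renormalization [14, 15].

The closest rigorous results concern other settings. Anomalous dissipation is known for the dyadic model [2, 6], where positivity is preserved, and for GOY and Sabra with multiplicative noise [3]. In dyadic-type models, non-uniqueness has been obtained from critical data [18] and by bringing in energy from infinite wavenumber [5]. Spontaneous stochasticity has been proved for a discrete multiscale model [16].

In this paper we prove the predicted scenario for (1.3), with an eddy viscosity, when $\lambda$ is large.

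### 1.1. Main result

Let $H^s$ be the space of sequences with $(k_n^su_n)\in\ell^2$. We use the following facts from [8, Theorems 4 and 5]. Each datum in $H^1$ has a unique strong solution $u\in C^1([0,T);H^1)$ on a maximal interval. This solution conserves energy and keeps any higher Sobolev regularity of the datum. If $T<\infty$, then $\sup_nk_n|u_n(t)|$ is unbounded on $[0,T)$.

A *weak solution* is a bounded $\ell^2$-valued function whose components satisfy (1.3). Its energy, and its energy flux through shell $n$, are

$$\mathcal E=\tfrac12\sum_nu_n^2,\qquad \Pi_n=\epsilon k_nu_{n-1}u_nu_{n+1}+k_{n+1}u_nu_{n+1}u_{n+2}.$$

For a cutoff $M$ and coefficients $\chi=(\chi_1,\chi_2)\in(0,\infty)^2$, let $u^{M,\chi}$ solve

$$\dot u_n=B_n(u)-\nu_nk_n|u_n|u_n,\quad u_n(0)=u_n^0\quad(1\le n\le M),\qquad u_n=0\quad(n>M),\tag{1.4}$$

where $\nu_{M-1}=\chi_1$, $\nu_M=\chi_2$, and all other $\nu_n$ vanish. This is the large-eddy regularization of [14, 15], with free coefficients and no noise term. The eddy viscosity $\nu_n|u_n|/k_n$ tends to zero as $M\to\infty$. The solution is global, and it loses energy at the rate

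$$D^{M,\chi}=\chi_1k_{M-1}|u_{M-1}|^3+\chi_2k_M|u_M|^3 .$$

Let $\mathcal U$ be the space of bounded continuous functions $[0,\infty)\to\ell^2$, with the supremum norm. A *$\chi$-limit* is a limit in $\mathcal U$ of a sequence $u^{M_j,\chi^j}$ with $M_j\in3\mathbb N$, $M_j\to\infty$ and $\chi^j\to\chi$.

**Theorem 1.1.** *Let $0<\epsilon<1$ and let $\mathcal X\subset(0,\infty)^2$ be compact. There are $\lambda_0,\eta>0$ such that the following holds for every $\lambda\ge\lambda_0$ and every real $u^0\in H^1$ with*

$$|k_1u_1^0-1|\le\eta,\qquad|k_2u_2^0-1|\le\eta,\qquad k_n|u_n^0|\le\eta\quad(n\ge3).$$

*The strong solution has a finite maximal existence time $T$. Every sequence $u^{M_j,\chi^j}$ with $M_j\to\infty$ and $\chi^j\in\mathcal X$ has a subsequence converging in $\mathcal U$. If $\chi\in\mathcal X$ and $u$ is a $\chi$-limit of such a sequence, then $u$ is a weak solution, equals the strong solution on $[0,T)$, and has the following properties.*

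1. *(Anomalous dissipation.) The energy is constant on $[0,T]$. On $(T,\infty)$ it is $C^1$, the rate $D:=-\mathcal E'$ is strictly positive, and $D^{M_j,\chi^j}\to D$ locally uniformly. Moreover, $t^2\mathcal E(t)$ stays between two positive constants as $t\to\infty$.*

2. *(Kolmogorov's law.) For every $t>T$, all $u_n(t)$ are positive, $\Pi_n(t)\to D(t)$ as $n\to\infty$, and*
$$\lim_{m\to\infty}k_{3m+i}^{1/3}u_{3m+i}(t)=\Big(\frac{c_iD(t)}{1+\epsilon}\Big)^{1/3},\qquad (c_0,c_1,c_2)=\Big(\frac\epsilon{\chi_2},\ \frac{\chi_1\chi_2}\epsilon,\ \frac1{\chi_1}\Big).\tag{1.5}$$

3. *(Non-uniqueness.) Limits belonging to different values of $\chi$ differ at every time $t>T$.*

**Theorem 1.2 (Spontaneous stochasticity).** *In the setting of Theorem 1.1, let $\chi$ be a random element of $\mathcal X$ that does not depend on $M$ or on time. The laws of $u^{M,\chi}$ on $\mathcal U$ have limit points as $M\to\infty$ in $3\mathbb N$. Each limit point is carried by weak solutions that equal the strong solution on $[0,T)$.*

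*If $\chi$ is not almost surely constant, then under each limit point the law of $u(t)$ is not a point mass, for any $t>T$. If the law of $\chi$ has no atoms, then neither has the law of $u(t)$, nor the law of the restriction of $(u_1,u_2)$ to any open interval in $(T,\infty)$.*

**Remark 1.3.** The datum $u^0=(k_1^{-1},k_2^{-1},0,\dots)$ is allowed. Its solution belongs to every $H^s$ before $T$. After $T$, each continuation in Theorem 1.1 has exactly the Onsager-critical decay $k_n^{-1/3}$. Thus, for large $\lambda$, weak solutions from smooth data can dissipate energy, and requiring the energy to be nonincreasing does not restore uniqueness.

**Remark 1.4.** The coefficients of [11] are covered, but the shell ratio $\lambda=2$ is not. We do not treat the linear viscosity $\nu k_n^2$, or data outside the real subsystem. We also do not prove that the $\chi$-limit is unique for a given $\chi$; the conclusions hold for every limit. As in [13], the randomness in Theorem 1.2 lies in the viscosity, and the limit law depends on its distribution.

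### 1.2. Rescaled variables

Set

$$\Omega=\lambda^{2/3},\qquad\Lambda=\epsilon\Omega^3,\qquad v_n=k_n^{1/3}u_n,\qquad\omega_n=\Lambda\Omega^nv_n=\Lambda k_nu_n.$$

In the variables $v_n$, equation (1.4) reads

$$\dot v_n=\Omega^n(S_n-L_n),\qquad S_n=\epsilon v_{n-2}v_{n-1}+(1-\epsilon)v_{n-1}v_{n+1},\qquad L_n=v_{n+1}v_{n+2}+\nu_n|v_n|v_n.\tag{1.6}$$

In the variables $\omega_n$, it reads

$$\dot\omega_n=\omega_{n-2}\omega_{n-1}+\frac{1-\epsilon}{\Lambda}\omega_{n-1}\omega_{n+1}-\frac{\epsilon}{\Lambda^2}\omega_{n+1}\omega_{n+2}-\frac{\nu_n}\Lambda|\omega_n|\omega_n.\tag{1.7}$$

Both (1.3) and (1.4) are invariant under $u(t)\mapsto\alpha u(\alpha t)$. We may therefore assume that $\omega(0)$ lies within $\eta$ of $(1,1,0,\dots)$ in $\ell^\infty$. For positive shells we write

$$\mu_n=v_n/v_{n-1},\qquad G_n=\dot v_n/v_n=\dot\omega_n/\omega_n,$$

and we put $G_0=0$.

The symbols $\lesssim$, $\asymp$, $O(\cdot)$ and $C$ involve constants that depend only on $\epsilon$ and $\mathcal X$. We will choose a small constant $\theta$, then a large constant $A$, and finally $\lambda_0$. A subscript $*$ allows dependence on $\theta$ and $A$. A subscript $\lambda$ allows dependence on $\lambda$ as well. No constant depends on $M$ or on $\chi\in\mathcal X$.

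### 1.3. Proof sketch

The two forms of the equation describe two regimes.

Call a shell *free* when the first term of (1.7) dominates. Free shells obey a triangular system in which $\log\omega_n$ is governed by the Fibonacci numbers. In Section 3 we use this to drive a front from the first shells up to the cutoff in bounded time. This is the blowup.

The free shells go on growing after the front has passed. The highest one eventually feels the damping and settles at an equilibrium determined by the two shells below it. We then call it *slaved*. The next shell does the same, and so a second front travels back down to the first shell.

Slaved shells are described by the steady states of (1.6), and these do not involve $\lambda$. In Section 2 we show that each slaved shell is restored to its equilibrium, uniformly in its distance from the cutoff. Consecutive restoring rates differ by a power of $\Omega$. This gives a maximum principle for all slaved shells at once, which we use in Section 4 to follow the descending front.

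The pattern of period three imposed at the cutoff is transmitted through the slaved shells without decay. It therefore survives the limit $M\to\infty$, which we take in Section 5.

Several ingredients have earlier sources. Fibonacci tails appear in [1, 9, 13]. The recursion for ratios of steady states is due to Biferale, Lambert, Lima and Paladin [4]. Removing the fastest variable first is Tikhonov's method [20], and adding one shell at a time to a closure is the point of view of [14]. Widely separated shells were used to construct blowup in [19]. For numerical work on the blowup itself, see [7].

## 2. Steady tails

In this section $v_1,\dots,v_M$ are arbitrary positive numbers, $M\ge5$, and the remaining $v_n$ are zero. For $2\le n\le M$ put $\Psi_n=\log(L_n/S_n)$, and define

$$V_n=v_{n-1}+\sqrt{v_{n-2}v_{n-1}}\quad(n<M),\qquad V_M=\sqrt{v_{M-2}v_{M-1}}.$$

**Theorem 2.1.** *For $2\le n\le M$ there is a smooth positive function $\Phi_n=\Phi_n(v_{n-2},v_{n-1})$, with $\Phi_2$ a multiple of $v_1$, such that the following hold. Write*

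$$x_n=\log(v_n/\Phi_n),\qquad x_{M+1}=x_{M+2}=0.$$

*(i) The derivatives of $\log\Phi_n$ with respect to $\log v_{n-2}$ and $\log v_{n-1}$ are $O(1)$.*

*(ii) $\Phi_n\asymp V_n$.*

*(iii) $\Psi_n=\varkappa_nx_n+O(|x_{n+1}|+|x_{n+2}|)$, where $\varkappa_n\asymp1$.*

*(iv) Suppose $|x_{n+1}|\le1$. Then $S_n\gtrsim\Phi_n^2e^{x_n/2}$ if $x_n\le0$, and $S_n\asymp_*v_n^2$ if $|x_n|\le A$.*

### 2.1. Parametrization by a ratio

Define

$$r_j=\frac{v_{j+1}}{v_{j-2}}=\mu_{j-1}\mu_j\mu_{j+1}\quad(3\le j<M),\qquad r_M=\chi_1\frac{\mu_{M-1}}{\mu_M},\qquad h(r)=1-\epsilon+\frac\epsilon r.$$

With the convention $r_2=\infty$, direct substitution gives

$$\Psi_j=\log r_{j+1}-\log h(r_j)\quad(2\le j<M),\qquad \Psi_M=\log(\chi_2\mu_{M-1}\mu_M^2/\epsilon).\tag{2.1}$$

We also need

$$\kappa(r):=-\frac{d\log h}{d\log r}=\frac{\epsilon}{\epsilon+(1-\epsilon)r}\in[0,1),\qquad\bar\kappa:=\kappa(1-\epsilon)<1.$$

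Fix $n\ge3$ and consider the equations $\Psi_j=0$ for $n\le j\le M$. Up to a common factor, their solutions $(v_{n-2},\dots,v_M)$ are parametrized by $r_n\in(0,\infty)$, as follows. The later ratios are $r_{j+1}=h(r_j)$. At the cutoff,

$$\mu_{M-1}=\Big(\frac{\epsilon r_M^2}{\chi_1^2\chi_2}\Big)^{1/3},\qquad\mu_M=\Big(\frac{\epsilon\chi_1}{\chi_2r_M}\Big)^{1/3}.\tag{2.2}$$

The remaining $\mu_j$ are found from $\mu_{j-1}=r_j/(\mu_j\mu_{j+1})$.

Write $\mu_{n-1}=m_n(r_n)$ for the resulting function, and let $a_n=d\log m_n/d\log r_n$. For $2\le n<M$, the equations with $j>n$ make $\mu_n\mu_{n+1}$ a function of $r_{n+1}$. Let $b_n$ be its logarithmic derivative.

**Lemma 2.2.** *Let $c=\min\{2/3,\,2-2\bar\kappa\}$. Then $c\le a_n\le2$, and $c\le1+\kappa b_n\le2$ for every $\kappa\in[0,1]$.*

*Proof.* By (2.2), $a_M=2/3$ and $b_{M-1}=1/3$. For $n<M$, the relation $\mu_{n-1}=r_n/(\mu_n\mu_{n+1})$ gives

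$$a_n=1+\kappa(r_n)b_n .$$

For $n\le M-2$, the relation $\mu_n\mu_{n+1}=r_{n+1}/\mu_{n+2}$ gives

$$b_{M-2}=1-\tfrac13\kappa(r_{M-1}),\qquad b_n=1-\kappa(r_{n+1})\kappa(r_{n+2})\,a_{n+3}\quad(n\le M-3).$$

Since $r_{n+2}=h(r_{n+1})>1-\epsilon$, we have $\kappa(r_{n+2})\le\bar\kappa$. If $0<a_{n+3}\le2$, it follows that $1-2\bar\kappa\le b_n\le1$. Both assertions now follow by downward induction on $n$. ∎

### 2.2. Completion of the proof of Theorem 2.1

By Lemma 2.2, $\log m_n$ is an increasing bi-Lipschitz function of $\log r_n$. So for given $v_{n-2},v_{n-1}>0$, the equations $\Psi_j=0$, $n\le j\le M$, have exactly one positive solution. Let $\Phi_n$ be its component $v_n$. For $n=2$ put $\Phi_2=m_3(1-\epsilon)v_1$. By uniqueness, the later components of the solution are obtained by applying $\Phi_{n+1},\Phi_{n+2},\dots$ in turn.

*Proof of (i).* Along the solution, $\mu_n=m_{n+1}(h(r_n))$ if $n<M$, and $\mu_M$ is given by (2.2). Thus $\log\mu_n$ is Lipschitz in $\log r_n$, and hence in $\log\mu_{n-1}$.

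*Proof of (ii).* If $r_j=1$, then all later ratios equal one and $\mu$ has period three. Hence $m_j(1)\asymp1$, and so $m_j(r)\asymp1$ whenever $r\asymp1$. This covers $n=2$.

Let $3\le n\le M-2$. Along the solution, $r_j\in[1-\epsilon,h(1-\epsilon)]$ for $j\ge n+2$. Therefore $\mu_{n+1}\asymp\mu_{n+2}\asymp1$, and

$$\mu_n\asymp r_{n+1}=h(r_n)\asymp1+\frac1{\mu_{n-1}\mu_n}.$$

This gives $\mu_n\asymp1+\mu_{n-1}^{-1/2}$, which is (ii). For the last two shells, (ii) follows from the equations

$$\chi_2\Phi_M^2=\epsilon v_{M-2}v_{M-1},\qquad \chi_1\Phi_{M-1}^2=\epsilon v_{M-3}v_{M-2}+(1-\epsilon)v_{M-2}\sqrt{\epsilon v_{M-2}\Phi_{M-1}/\chi_2}.$$

*Proof of (iii).* We have $\Psi_M=2x_M$. For $n<M$, replace $v_{n+1}$ and $v_{n+2}$ by the values that solve $\Psi_j=0$ for $j>n$. By (i), this changes their logarithms, and hence $\Psi_n$, by $O(|x_{n+1}|+|x_{n+2}|)$.

Call the new value $\widehat\Psi_n$. It vanishes when $x_n=0$. Keep $v_{n-2}$ and $v_{n-1}$ fixed, and use $r_{n+1}$ as the parameter. Then (2.1) gives

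$$\frac{d\widehat\Psi_n}{d\log r_{n+1}}=1+\kappa(r_n)b_n,\qquad\frac{dx_n}{d\log r_{n+1}}=a_{n+1}.$$

Both derivatives lie in $[c,2]$ by Lemma 2.2. This proves (iii).

*Proof of (iv).* We have $S_M=\chi_2\Phi_M^2$. For $n<M$, part (ii) gives

$$\sqrt{v_{n-1}v_n}\lesssim v_{n+1}\lesssim v_n+\sqrt{v_{n-1}v_n},\qquad v_n\gtrsim v_{n-1}e^{x_n},\qquad\Phi_n^2\asymp v_{n-2}v_{n-1}+v_{n-1}^2 .$$

Thus $S_n\gtrsim v_{n-2}v_{n-1}+v_{n-1}^2e^{x_n/2}$, and $S_n\lesssim_*\Phi_n^2$ when $|x_n|\le A$. Both assertions follow. ∎

## 3. Free shells and the ascending front

From now on $\omega$ solves (1.7). For $n\ge3$ define

$$g_n=\frac{\omega_{n-2}\omega_{n-1}}{\omega_n},\qquad\rho_n=\frac{\omega_n}{g_n}=\frac{\omega_n^2}{\omega_{n-2}\omega_{n-1}}.$$

Put $g_1=g_2=g_3$, and $\rho_j=\omega_j/g_3$ for $j=1,2$. For $n\ge4$ define

$$Q_n=\frac{\omega_{n-1}^2}{\omega_{n-3}},\qquad p_n=\frac{\omega_n}{Q_n}=\frac{g_{n-1}}{g_n}.$$

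For $m\ge3$, let $(\mathcal C_m)$ denote the conditions

$$\omega_1,\omega_2\in[\tfrac12,2],\qquad\omega_3\ge\tfrac12,\qquad0.45\le p_n\le0.7\quad(4\le n\le m).$$

They imply that $\omega_1,\dots,\omega_m$ are positive.

### 3.1. The Fibonacci structure

Let $F_0=0$, $F_1=1$ and $F_n=F_{n-1}+F_{n-2}$. For $n\ge3$ we have

$$\tfrac12F_n\le F_{n-1}\le\tfrac23F_n,\qquad F_{n-2}\le\tfrac12F_n,\qquad F_{n-3}\le\tfrac13F_n.$$

**Lemma 3.1.** *Under $(\mathcal C_m)$ there is a number $\xi\asymp\omega_3$ such that*

$$\rho_n\asymp\xi^{F_n},\qquad(10/7)^n\lesssim\xi g_n\lesssim(20/9)^n\quad(1\le n\le m),\qquad\frac{\omega_n}{\omega_{n-1}}=\Omega\mu_n\asymp\xi^{F_{n-2}}\quad(2\le n\le m).$$

*Proof.* Set $p_2=p_3=1$. Then $\rho_n=\rho_{n-1}\rho_{n-2}\,p_n^2p_{n-1}$ for $n\ge3$. Also $\rho_1\asymp\rho_2\asymp\omega_3$.

Let $\ell_0=0$ and $\ell_n=\log\rho_n$. The numbers $d_n=\ell_n-\ell_{n-1}-\ell_{n-2}$, $2\le n\le m$, are bounded, and

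$$\ell_n=F_n\ell_1+\sum_{j=2}^nF_{n-j+1}d_j.$$

Let $\varphi$ be the golden ratio, and define $\log\xi=\ell_1+\sum_{j=2}^m\varphi^{1-j}d_j$. Binet's formula gives $|F_{n-j+1}-\varphi^{1-j}F_n|\lesssim\varphi^{j-n}$ for $j\le n$, and $\varphi^{1-j}F_n\lesssim\varphi^{n-j}$ for $j>n$. Hence $\ell_n=F_n\log\xi+O(1)$.

The other bounds follow from $g_3\asymp1/\omega_3$, the bounds on $p_n$, and $\omega_n=\rho_ng_n$. ∎

### 3.2. Persistence of the free regime

For $n\ge3$ write $\dot\omega_n=\omega_{n-2}\omega_{n-1}(1+e_n)$, where

$$e_n=\frac{1-\epsilon}\epsilon\,\frac{v_{n+1}}{v_{n-2}}-\frac1\epsilon\,\frac{v_{n+1}v_{n+2}}{v_{n-2}v_{n-1}}-\frac{\nu_n}\Lambda\,\frac{|\omega_n|\omega_n}{\omega_{n-2}\omega_{n-1}}.$$

We say that the first $m$ shells are *free* if $(\mathcal C_m)$ holds, $\rho_m\le\theta\Lambda$, and

$$\frac{|v_{m+1}|}{v_{m-2}}+\frac{|v_{m+1}v_{m+2}|}{v_{m-2}v_{m-1}}\le\theta^{1/4}.\tag{3.1}$$

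**Lemma 3.2.** *Let $\theta$ be small and $\Lambda\ge1/\theta$. If the first $m$ shells are free, then*

$$|e_n|\le\tfrac1{100},\qquad\dot\rho_n\ge\tfrac34g_n\rho_n\quad(3\le n\le m),\qquad|G_1|+|G_2|\le C\frac{g_3\rho_3}\Lambda\le\frac{g_3}{100}.\tag{3.2}$$

*Moreover, for $4\le n\le m$, and also for $n=m+1$ if $|e_{m+1}|\le1/100$,*

$$\dot Q_n>0,\qquad0.487\le\dot\omega_n/\dot Q_n\le0.681.\tag{3.3}$$

*Proof.* By Lemma 3.1, $\rho_n\lesssim1+\rho_m\lesssim\theta\Lambda$ for $n\le m$. For $3\le n<m$,

$$\frac{v_{n+1}}{v_{n-2}}\asymp\frac{\xi^{2F_{n-1}}}{\Omega^3}\lesssim\frac{1+\rho_m}\Lambda\lesssim\theta.$$

The second term of $e_n$ is a product of two ratios of this form. Together with (3.1), this gives $|e_n|\lesssim\theta^{1/4}$ for $3\le n\le m$. It also gives $|\omega_4|\lesssim\Lambda$. The first two equations in (1.7) then show that $|G_1|+|G_2|\lesssim\omega_3/\Lambda\asymp g_3\rho_3/\Lambda$.

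Since $G_n=g_n(1+e_n)$, we obtain

$$\dot\rho_n/\rho_n=2G_n-G_{n-1}-G_{n-2}\ge\big(1.98-1.01\,(0.7+0.49)\big)g_n\ge\tfrac34g_n.$$

In the same way, $\dot Q_n/Q_n=2G_{n-1}-G_{n-3}$ lies between $1.485\,g_{n-1}$ and $2.03\,g_{n-1}$. Finally, $g_{n-1}Q_n=\omega_{n-2}\omega_{n-1}$. This proves (3.3). ∎

By (3.3), $p_n=\omega_n/Q_n$ is strictly increasing when it equals $0.45$, and strictly decreasing when it equals $0.7$. By (3.2), $\omega_3$ increases and $|G_1|+|G_2|\lesssim\dot\rho_3/\Lambda$. The last bound shows that the total change of $\log\omega_1$ and $\log\omega_2$ while they are free is $O(\theta)$.

We will start from a time at which $\omega_1$ and $\omega_2$ are within $1/100$ of one. Thus **$(\mathcal C_m)$ persists as long as $\rho_m\le\theta\Lambda$ and (3.1) hold.**

### 3.3. The front reaches the cutoff

**Proposition 3.3.** *There is $m_0\ge5$ such that, for large $\lambda$, small $\eta$ and all $M\ge m_0$, there are times $s_{m_0}<\dots<s_M\le C$ with the following properties.*

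* *On $[0,s_{m_0}]$, we have $\max_n|\omega_n|\le C$.*
* *At $s_m$, condition $(\mathcal C_m)$ holds, $\omega_m=1$, and $\max_{n>m}|\omega_n|\le1/100$.*
* *On $[s_m,s_{m+1}]$, the first $m$ shells are free, $\rho_m\le1$, and $\max_{n>m}|\omega_n|\le1$.*

*Proof.* We first record a consequence of Lemma 3.1. Suppose that $(\mathcal C_m)$ holds, $\omega_m=1$, and $m$ is large. Then $1\asymp g_m\xi^{F_m}\gtrsim(10/7)^m\xi^{F_m-1}$, so

$$\xi<1,\qquad\xi^{F_m}\lesssim0.7^m,\qquad\xi^{F_{m-1}}\lesssim0.7^{m/2}.\tag{3.4}$$

*The first time.* The triangular system $\dot{\bar\omega}_n=\bar\omega_{n-2}\bar\omega_{n-1}$ with datum $(1,1,0,\dots)$ has the solution

$$\bar\omega_n=\bar c_nt^{F_n-1},\qquad\bar c_1=\bar c_2=1,\qquad\bar c_n=\frac{\bar c_{n-1}\bar c_{n-2}}{F_n-1}\le1 .$$

For this solution, $p_n=(F_{n-1}-1)/(F_n-1)\in[\frac12,\frac23]$.

Let $\bar s\ge1$ be the time at which $\bar\omega_{m_0}=1$. Apply Lemma 3.1 at this time, with an arbitrarily large upper index. As in (3.4), we get $\bar\omega_n/\bar\omega_{n-1}\lesssim0.7^{m_0/2}$ for all $n>m_0$. Thus $\sup_{n>m_0}\bar\omega_n\le1/400$ if $m_0$ is large. In particular, $\bar\omega$ is bounded in $\ell^\infty$ up to a time slightly beyond $\bar s$.

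System (1.7) differs from the truncated triangular system by a quadratic map of norm $O(1/\Lambda)$ on $\ell^\infty$. By continuous dependence, there is a time $s_{m_0}$ near $\bar s$ with the required properties. At that time $\max_{n>m_0}|\omega_n|\le1/200$, and $\omega_1,\omega_2$ are within $1/100$ of one.

*The step from $m$ to $m+1$.* Consider the largest interval starting at $s_m$ on which $(\mathcal C_m)$ holds and

$$\rho_m\le1,\qquad\omega_m\ge1,\qquad|\omega_{m+1}|\le1,\qquad\max_{n\ge m+2}|\omega_n|\le1/50.$$

On it, Lemma 3.1 gives $\omega_{m-1},\omega_{m-2}\gtrsim\omega_m\ge1$. Hence (3.1) holds and $|e_{m+1}|\lesssim1/\Lambda$. So Lemma 3.2 applies, including (3.3) for $n=m+1$. In particular, $\omega_m$ increases and $\dot\omega_{m+1}\gtrsim1$.

Write $Q=Q_{m+1}$. By (3.4), $Q(s_m)=\omega_m/\omega_{m-2}\lesssim0.7^{m/2}$. By (3.3), $Q\le3$ throughout the interval. On the other hand,

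$$Q\asymp g_m\xi^{F_{m+1}}\gtrsim(10/7)^m\xi^{F_{m+1}-1}.$$

It follows that $\xi<1$ and $\rho_m\lesssim0.7^{m/2}$.

For $n\ge m+2$ we have $|\dot\omega_n|\lesssim\omega_m=g_m\rho_m\lesssim\dot\rho_m$. These shells therefore change by at most $C\,0.7^{m/2}$. We take $m_0$ so large that the sum of these changes over all $m\ge m_0$ is below $1/200$.

The interval can thus end only when $\omega_{m+1}=1$. Call this time $s_{m+1}$. Integrating (3.3) gives

$$\frac{0.99}{0.681}\le Q(s_{m+1})\le\frac{1.01}{0.487}+C\,0.7^{m/2}.$$

Hence $p_{m+1}=1/Q\in(0.45,0.7)$, which is $(\mathcal C_{m+1})$.

Finally, $\dot\omega_3\gtrsim1$ after $s_{m_0}$, while $\omega_3\asymp\xi<1$ at $s_M$. So $s_M\le C$. ∎

## 4. The descending front

Put $K=\Omega^{1/8}$ and $t_{M+1}=s_M$. For $N=M,M-1,\dots,3$, let $t_N$ be the first time after $t_{N+1}$ at which $\rho_N=\theta\Lambda$. Let $t_2$ be the first time after $t_3$ at which $\mu_2=\theta$, and put $t_1=\infty$. *Stage $N$* is the time interval from $t_N$ to $t_{N-1}$.

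**Theorem 4.1.** *For suitable $\theta$ and $A$, and all large $\lambda$, the times $t_M<\dots<t_2$ exist and are at most $C_\lambda$. The following hold.*

* *In stage $N\ge4$, the first $N-1$ shells are free.*
* *In stage $N\le M$, all of $v_1,\dots,v_M$ are positive, and*
$$|x_n|\le AK^{N-n}\quad(N\le n\le M),\qquad\mu_n\lesssim_*1\quad(N<n\le M).\tag{4.1}$$
* *In stage 3, the product $v_1v_2$ increases. In stage 2, $-\dot v_1\asymp_*\Omega v_1^2$.*

Stage $M+1$ is immediate, since (3.1) is trivial for $m=M$. As long as the first three shells are free, we have $\dot\omega_3\gtrsim1$ and $\omega_3^2\asymp\rho_3\lesssim\Lambda$. Once the estimates for the stages $N\ge4$ are proved, this shows that all those stages end by time $C\Lambda^{1/2}$.

### 4.1. A maximum principle for slaved shells

Let $W_n=\Omega^nv_n$. By (1.6) and Theorem 2.1(i),

$$G_n=\Omega^n\frac{S_n}{v_n}\big(1-e^{\Psi_n}\big),\qquad\dot x_n=G_n+O(|G_{n-1}|+|G_{n-2}|).\tag{4.2}$$

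**Lemma 4.2.** *Let $2\le N\le M$ and $0<\beta\le A$. Suppose that at some time $v_1,\dots,v_M$ are positive, that $\mu_{N-1}\gtrsim\Omega^{-1}$ if $N\ge3$, and that*

$$|x_n|\le\beta K^{N-n}\quad(N\le n\le M),\qquad|G_{N-1}|+|G_{N-2}|\lesssim_*\beta W_N.$$

*If $\lambda$ is large, then $W_{n+1}\ge\Omega^{1/2}W_n$ and $\mu_{n+1}\lesssim_*1$ for $N\le n<M$. Moreover, if $|x_n|=\beta K^{N-n}$ for some $n\ge N$, then*

$$\frac d{dt}|x_n|\le-c_*W_n|x_n|+\begin{cases}C(|G_{N-1}|+|G_{N-2}|),&n=N,\\0,&n>N.\end{cases}$$

*Proof.* By Theorem 2.1(ii), $\mu_n\gtrsim_*1$ for $N\le n<M$. Hence $\mu_{n+1}\lesssim_*1+\mu_n^{-1/2}\lesssim_*1$. If $N<M$, then also

$$\mu_{M-1}\lesssim_*1+\mu_{M-2}^{-1/2}\lesssim_*\Omega^{1/2},\qquad\mu_M\gtrsim_*\mu_{M-1}^{-1/2}\gtrsim_*\Omega^{-1/4}.$$

Since $W_{n+1}/W_n=\Omega\mu_{n+1}$, the first assertions follow.

We may assume $A\le K$. Parts (iii) and (iv) of Theorem 2.1, with (4.2), give $|G_j|\lesssim_*W_j\beta K^{N-j}$ for all $j\ge N$. At an index where equality holds, they give $\Psi_n=(\varkappa_n+O(1/K))x_n$, and hence

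$$G_n\operatorname{sgn}x_n\le-c_*W_n|x_n|.$$

For $n=N$ this is the claim. For $n>N$, the bounds just obtained and the hypothesis on $G_{N-1}$ give

$$|G_{n-1}|+|G_{n-2}|\lesssim_*K\Omega^{-1/2}W_n|x_n|.$$

This is absorbed by the restoring term when $\lambda$ is large. ∎

### 4.2. The stages with $N\ge3$

Let $3\le N\le M$. Assume that stage $N+1$ has been completed, and that

$$|x_n(t_N)|<AK^{N-n}\qquad(N<n\le M).\tag{4.3}$$

This assumption is empty for $N=M$.

We introduce a rate $\gamma$ for the lower shells, and a number $\Gamma$ that measures how much faster shell $N$ is. They are defined by

$$\Gamma\gamma=\Omega^N\sqrt{v_{N-2}v_{N-1}},\qquad\gamma=g_{N-1}\ \text{ if }N\ge4,\qquad\Gamma=\Omega\mu_2\ \text{ if }N=3.$$

By Theorem 2.1(ii), $\Omega^N\Phi_N\gtrsim\Gamma\gamma$. Fix $C_1\ge1$ such that $v_N=C_1V_N$ implies $x_N\ge1$. We will prove that throughout the stage

$$v_N\le C_1V_N,\qquad|x_n|\le\beta K^{N-n}\quad(N\le n\le M),\qquad\beta:=A\min\{1,(K/\Gamma)^{1/2}\}.\tag{4.4}$$

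**Step 1: the start of the stage.** At $t_N$, condition $(\mathcal C_N)$ holds and $\xi^{F_N}\asymp\theta\Lambda$. Hence $\mu_{N-1}\asymp\xi^{F_{N-3}}/\Omega\lesssim1$, and so $V_N\asymp\sqrt{v_{N-2}v_{N-1}}$.

The identity $\rho_N=\theta\Lambda$ means that $v_N^2=\epsilon\theta v_{N-2}v_{N-1}$. Thus $v_N<V_N$ and $x_N=\frac12\log\theta+O(1)$. Step 2 shows that $\Gamma(t_N)\lesssim1$, so $\beta(t_N)=A$. Therefore (4.4) holds strictly at $t_N$ when $A$ is large.

The stage has positive length. Indeed, $\rho_{N-1}\lesssim(\theta\Lambda)^{2/3}$ at $t_N$ if $N\ge4$, and $\mu_2\asymp1/\Omega$ if $N=3$.

**Step 2: the lower shells.** We claim that as long as (4.4) holds in the stage,

$$|G_{N-1}|+|G_{N-2}|+|\dot\Gamma|/\Gamma\lesssim\gamma,\qquad\dot V_N\ge0,\qquad\mu_{N-1}\gtrsim\Omega^{-1},\tag{4.5}$$

$$\Gamma\gtrsim\theta^{1/2},\qquad\Gamma(t_N)\lesssim1,\qquad\Gamma(t_{N-1})\gtrsim_*\Omega^{3/4}.\tag{4.6}$$

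The constants without a subscript do not depend on $\theta$ or $A$. In both cases below we use the following consequence of (4.4) and $|x_{N+1}|\le1$:

$$v_N+v_{N+1}\lesssim v_{N-1}+\sqrt{v_{N-2}v_{N-1}}.\tag{4.7}$$

*Case $N\ge4$.* Put $m=N-1$. While $(\mathcal C_m)$ holds, we have $\xi^{F_m}\lesssim\theta\Omega^3$, and Lemma 3.1 gives

$$\mu_m\mu_{m-1}\asymp\frac{\xi^{F_{m-1}}}{\Omega^2}\lesssim\theta^{2/3},\qquad\mu_{m-1}\asymp\frac{\xi^{F_{m-3}}}\Omega\lesssim\theta^{1/3}.$$

By (4.7),

$$\frac{v_{m+1}}{v_{m-2}}\lesssim\mu_m\mu_{m-1}+\mu_m^{1/2}\mu_{m-1}\lesssim\theta^{1/2},\qquad\frac{v_{m+1}v_{m+2}}{v_{m-2}v_{m-1}}\lesssim\frac{\rho_m}{\Omega^3}+\mu_m\mu_{m-1}\lesssim\theta^{2/3}.$$

So (3.1) holds if $\theta$ is small, and the first $m$ shells remain free.

In particular, $\rho_m$ increases from a value $\gtrsim(\theta\Lambda)^{1/2}$, so $\xi>1$. Lemmas 3.1 and 3.2 now give (4.5). For (4.6), note that

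$$\Gamma^2\asymp\frac{\rho_m\rho_{m-1}}\Lambda\asymp\frac{\rho_m^{F_N/F_m}}\Lambda,\qquad\frac32\le\frac{F_N}{F_m}\le2.$$

At $t_N$ this is comparable to $\rho_N/\Lambda=\theta$. Afterwards it remains $\gtrsim\theta$, because $\rho_m$ increases. At $t_{N-1}$ it is $\gtrsim_*\Lambda^{1/2}$.

*Case $N=3$.* Here $v_2\le\theta v_1$, so (4.7) gives $v_3+v_4\lesssim\sqrt{v_1v_2}\le\theta^{1/2}v_1$. The first two equations in (1.6) give

$$G_2=\frac{\Omega^2v_3}{v_2}\big((1-\epsilon)v_1-v_4\big)\asymp\frac{\Omega^2v_3}{\mu_2}\lesssim\gamma,\qquad|G_1|=\Omega\mu_2v_3\le\tfrac12G_2.$$

Hence $v_2$, $v_1v_2$ and $\mu_2$ all increase. The quantity $\Gamma=\Omega\mu_2$ grows from a value $\asymp1$ to $\theta\Omega$. This proves (4.5) and (4.6).

Since $x_3\ge-A$, we also have $G_2\gtrsim_*\Omega^2\sqrt{v_1v_2}\ge c_\lambda$. So stage 3 has length at most $C_\lambda$.

**Step 3: no inequality in (4.4) fails.** We have $W_N\gtrsim_*\Gamma\gamma$ and $\beta\Gamma\gtrsim\theta^{1/2}$. Hence $\gamma\lesssim_*\beta W_N$, and Lemma 4.2 applies. By (4.5), $|\dot\beta|\lesssim\gamma\beta$, with one-sided derivatives at $\Gamma=K$. We check the four ways in which equality could be reached.

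* Suppose $v_N=C_1V_N$. Then $x_N\ge1$, so $\Psi_N>0$ by Theorem 2.1(iii). Thus $\dot v_N<0\le C_1\dot V_N$.

* Suppose $|x_n|=\beta K^{N-n}$ with $n>N$. Then $|x_n|$ decreases at a relative rate of at least $c_*W_n\gtrsim_*\Omega^{1/2}\gamma$. This exceeds the relative rate of change of $\beta$.

* Suppose $|x_N|=\beta$ and $\Gamma\ge K$. Then $W_N\beta\gtrsim_*K\gamma$. So $\frac d{dt}|x_N|\le-c_*K\gamma+C\gamma<\dot\beta$.

* Suppose $|x_N|=\beta$ and $\Gamma<K$, so that $\beta=A$. Since $v_N\le C_1V_N$ gives $x_N\le C$, we must have $x_N=-A$. Then $\Psi_N\le-1$ for large $A$. By (4.2) and Theorem 2.1(iv),
$$G_N\gtrsim\Omega^N\Phi_Ne^{A/2}\gtrsim\theta^{1/2}e^{A/2}\gamma .$$
We choose $A$ so large, depending on $\theta$, that this and (4.5) give $\dot x_N>0$.

In each case the solution moves strictly into the region (4.4). Therefore (4.4) holds throughout the stage, and (4.1) follows.

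**Step 4: the end of the stage.** By (4.6), $\beta(t_{N-1})\lesssim_*\Omega^{-5/16}$. This is smaller than $A/K$ for large $\lambda$. Hence (4.4) gives (4.3) with $N$ replaced by $N-1$.

### 4.3. The last stage and completion of the proof of Theorem 4.1

At $t_2$ we have $x_2=\log\theta+O(1)$, and (4.3) holds with $N=2$. So, for large $A$, the inequalities $|x_n|\le AK^{2-n}$, $2\le n\le M$, hold strictly at $t_2$.

As long as they hold, $v_1\asymp_*v_2\asymp_*v_3$. Therefore

$$-G_1=\Omega v_2v_3/v_1\asymp_*\Omega v_1,\qquad W_2\asymp_*\Omega^2v_1.$$

Lemma 4.2 applies with $N=2$ and $\beta=A$. Since $|G_1|\lesssim_*W_2/\Omega$, it shows that none of these inequalities can fail. They therefore hold for all $t\ge t_2$, and $-\dot v_1\asymp_*\Omega v_1^2$. ∎

## 5. The inviscid limit

We now fix $\lambda\ge\lambda_0$ and the datum. In this section all constants may depend on them.

### 5.1. Compactness

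**Lemma 5.1.** *Uniformly in $M\ge m_0$ and $\chi\in\mathcal X$,*

$$|u_n(t)|\le C2^{-n}\quad(t\ge0),\qquad\mathcal E(t)\asymp u_1(t)^2\asymp(1+t)^{-2}\quad(t\ge t_2).$$

*Consequently, the family $\{u^{M,\chi}\}$ is precompact in $\mathcal U$. Every limit point as $M\to\infty$ is a weak solution with datum $u^0$.*

*Proof.* A free shell has $\omega_n=\rho_ng_n\lesssim\Lambda(20/9)^n$, and so $u_n\le C2^{-n}$. Before $s_M$, the other shells have bounded $\omega_n$ by Proposition 3.3. The first two shells are always bounded by the energy.

In stage $N\le M$, Theorem 2.1(ii) and (4.1) give $u_N\le C(u_{N-1}+u_{N-2})$. They also give $u_n/u_{n-1}=\lambda^{-1/3}\mu_n\le1/2$ for $n>N$. This proves the first bound, and shows that $\mathcal E\asymp u_1^2$ in stage 2.

The product $v_1v_2$ increases in stage 3, so $v_1(t_2)\asymp1$. Integrating $-\dot v_1\asymp v_1^2$ and using $t_2\le C$ gives the decay rate.

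For each fixed $n$, $\dot u_n$ is uniformly bounded. Precompactness follows from the Arzelà–Ascoli theorem and the two uniform bounds. For $M\ge n+2$, the $n$th equation in (1.4) is that of (1.3), so it passes to the limit. ∎

### 5.2. The Kolmogorov range

**Lemma 5.2.** *Let $I\subset(0,\infty)$ be a compact interval and let $n_0\ge2$. There are $C$ and $q<1$, depending on $I$ and $n_0$, with the following property. If $M\ge\max\{m_0,n_0+5\}$ and $t_{n_0}\le\min I$, then on $I$*

$$C^{-1}\le v_n\le C\quad(1\le n\le M),\qquad|\log r_n|+|\Psi_n|\le Cq^n\quad(n_0<n\le M).$$

*Proof.* Each time in $I$ belongs to a stage $N\le n_0$. We first bound $v_1,\dots,v_{n_0+3}$. The upper bounds come from Lemma 5.1.

For the lower bounds, consider first the shells below $N$. If $N\ge4$, we use Lemma 3.1 and $\xi>1$. If $N=3$, we use the monotonicity of $v_1v_2$. If $N=2$, we use Lemma 5.1. The lower bounds extend to the shells $n\ge N$ because $x_n\ge-A$ and $\Phi_n\gtrsim v_{n-1}$.

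By (4.1) and Theorem 2.1(iii), $|\Psi_n|\le CK^{-n}$ for $n\ge n_0$. By (2.1), $r_{n+1}=h(r_n)e^{\Psi_n}$. Since $h\ge1-\epsilon$, all $r_n$ with $n>n_0$ are bounded below by some $c\in(0,1)$. Since $h(1)=1$,

$$|\log r_{n+1}|\le\kappa(c)|\log r_n|+CK^{-n},\qquad\kappa(c)<1.$$

This gives the geometric bound on $\log r_n$. The bounds on the remaining $v_n$ follow from $v_{n+3}=r_{n+2}v_n$. ∎

### 5.3. The cascade starts at the blowup time

**Lemma 5.3.** *The maximal existence time $T$ of the strong solution is finite. As $M\to\infty$, the functions $u^{M,\chi}$ converge to the strong solution on compact subsets of $[0,T)$. For every $\tau>T$ there is $n_0$ such that $t_{n_0}\le\tau$ for all large $M$ and all $\chi\in\mathcal X$.*

*Proof.* On a compact subset of $[0,T)$, the sequence $(\omega_n)$ of the strong solution tends to zero uniformly as $n\to\infty$. Its truncation therefore solves (1.7) up to an error that tends to zero in $\ell^\infty$. The vector field in (1.7) is locally Lipschitz on $\ell^\infty$, uniformly in $M$ and $\chi$. Grönwall's inequality gives convergence of $\omega^{M,\chi}$ in $\ell^\infty$.

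Apply Lemma 5.2 with $n_0=2$, at a fixed time beyond all the times $t_2$. It shows that $\|\omega^{M,\chi}\|_{\ell^\infty}\to\infty$ at that time. Hence $T<\infty$.

Now fix $n\ge m_0$. By Proposition 3.3 and Lemma 3.1, $\|\omega^{M,\chi}\|_{\ell^\infty}\le C_n$ on $[0,s_n]$. If $s_n\ge T$ for arbitrarily large $M$, the strong solution would obey the same bound on $[0,T)$. This contradicts the continuation criterion. So $s_n<T$ for all large $M$, uniformly in $\chi$.

Between $s_n$ and $t_n$, the quantity $\rho_n$ increases from $1/g_n(s_n)\gtrsim0.45^n$ to $\theta\Lambda$. By (3.2) and Lemma 3.1, its logarithmic derivative is at least $c(10/7)^n$. Thus

$$t_n-s_n\le Cn\,0.7^n .$$

It remains to choose $n_0$ so that the right-hand side is smaller than $\tau-T$. ∎

### 5.4. Completion of the proof of Theorem 1.1

Lemmas 5.1 and 5.3 give the assertions that precede the numbered list. They also give the decay rate of the energy. The energy is constant on $[0,T]$, because the strong solution conserves it and $u$ is continuous in $\ell^2$.

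Let $u$ be the limit of $u^{M_j,\chi^j}$, and let $I\subset(T,\infty)$ be a compact interval. By Lemma 5.3, Lemma 5.2 applies on $I$ for all large $j$. In particular,

$$|\log(v_{n+3}/v_n)|\le Cq^n\qquad(n_0\le n\le M_j-3),$$

uniformly in $j$. So the components of $u$ are positive on $I$, and the limits

$$z_i(t)=\lim_{m\to\infty}k_{3m+i}^{1/3}u_{3m+i}(t)\qquad(i=0,1,2)$$

exist uniformly on $I$. They are positive and continuous.

Because $M_j\in3\mathbb N$, the same estimate shows that the last three components $(v_{M_j-2},v_{M_j-1},v_{M_j})$ of the approximations converge uniformly to $(z_1,z_2,z_0)$. Lemma 5.2 also gives $r_{M_j}\to1$ and $\Psi_{M_j}\to0$. By the definition of $r_M$ and (2.1), we obtain

$$\chi_1z_2^2=z_0z_1,\qquad\chi_2z_0^2=\epsilon z_1z_2.\tag{5.1}$$

Put $J=z_0z_1z_2>0$. Then (5.1) says that $z_i^3=c_iJ$, with $c_i$ as in (1.5). It follows that, uniformly on $I$,

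$$D^{M_j,\chi^j}=\chi_1^jv_{M_j-1}^3+\chi_2^jv_{M_j}^3\longrightarrow(1+\epsilon)J .$$

The energies converge uniformly, so $-\mathcal E'=(1+\epsilon)J$ on $(T,\infty)$. For the limit solution,

$$\Pi_n=\epsilon v_{n-1}v_nv_{n+1}+v_nv_{n+1}v_{n+2}\longrightarrow(1+\epsilon)J .$$

This proves assertions 1 and 2. Finally, (5.1) recovers $\chi$ from the single state $u(t)$ at any time $t>T$. This proves assertion 3. ∎

### 5.5. Proof of Theorem 1.2

By Lemma 5.1, the pairs $(\chi,u^{M,\chi})$ take values in a fixed compact subset of $\mathcal X\times\mathcal U$. Their laws therefore have limit points. Every limit point of the laws of $u^{M,\chi}$ is the second marginal of such a joint limit $\mathsf P$. The first marginal of $\mathsf P$ is the law of $\chi$.

The map $\chi\mapsto u^{M,\chi}$ is continuous, so the $M$th joint law is supported on its graph. Each point $(\chi,u)$ in the support of $\mathsf P$ is then a limit of points of these graphs. In other words, $u$ is a $\chi$-limit, and Theorem 1.1 applies to it.

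Fix $t>T$. By (5.1), $\mathsf P$-almost surely

$$\chi=\Big(\frac{z_0z_1}{z_2^2},\ \frac{\epsilon z_1z_2}{z_0^2}\Big),$$

and the right-hand side is a Borel function of $u(t)$. The law of $\chi$ is thus an image of the law of $u(t)$. If the law of $u(t)$ is a point mass, so is the law of $\chi$. If it has an atom, so has the law of $\chi$.

Finally, let $I\subset(T,\infty)$ be an open interval. Since $u_{n+1}>0$ on $I$, the $n$th equation in (1.3) determines $u_{n+2}$ on $I$ from the lower shells. By induction, $(u_1,u_2)|_I$ determines $u|_I$, and hence $\chi$. An atom of its law would again give an atom of the law of $\chi$. ∎

## References

[1] K. H. Andersen, T. Bohr, M. H. Jensen, J. L. Nielsen and P. Olesen, *Pulses in the zero-spacing limit of the GOY model*, arXiv:chao-dyn/9905016.

[2] D. Barbato, F. Flandoli and F. Morandin, *Energy dissipation and self-similar solutions for an unforced inviscid dyadic model*, Trans. Amer. Math. Soc. 363 (2011).

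[3] D. Barbato and F. Morandin, *Stochastic inviscid shell models: well-posedness and anomalous dissipation*, arXiv:1211.2910.

[4] L. Biferale, A. Lambert, R. Lima and G. Paladin, *Transition to chaos in a shell model of turbulence*, Physica D 80 (1995).

[5] A. Cheskidov, M. Dai and S. Palasek, *Cascade mechanisms for Navier–Stokes blow-up*, arXiv:2609.26790.

[6] A. Cheskidov and S. Friedlander, *The vanishing viscosity limit for a dyadic model*, Physica D 238 (2009).

[7] C. Campolina, E. Simonnet and S. Thalabard, *Non-unique self-similar blowups in shell models: insights from dynamical systems and machine-learning*, arXiv:2501.07377.

[8] P. Constantin, B. Levant and E. S. Titi, *A note on the regularity of inviscid shell model of turbulence*, arXiv:physics/0607060.

[9] T. Dombre and J.-L. Gilson, *Intermittency, chaos and singular fluctuations in the mixed Obukhov–Novikov shell model of turbulence*, Physica D 111 (1998).

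[10] E. B. Gledzer, *System of hydrodynamic type admitting two quadratic integrals of motion*, Sov. Phys. Dokl. 18 (1973).

[11] T. Kim, *Finite-time blowup in the inviscid GOY and Sabra models*, arXiv:2611.32870.

[12] V. S. L'vov, E. Podivilov, A. Pomyalov, I. Procaccia and D. Vandembroucq, *Improved shell model of turbulence*, Phys. Rev. E 58 (1998).

[13] A. A. Mailybaev, *Spontaneous stochasticity of velocity in turbulence models*, arXiv:1504.00575.

[14] A. A. Mailybaev, *RG approach to the inviscid limit for shell models of turbulence*, arXiv:2408.04659.

[15] A. A. Mailybaev, *RG theory of spontaneous stochasticity for Sabra model of turbulence*, arXiv:2510.01204.

[16] A. A. Mailybaev and A. Raibekas, *Spontaneously stochastic Arnold's cat*, Arnold Math. J. 9 (2023).

[17] K. Ohkitani and M. Yamada, *Temporal intermittency in the energy cascade process and local Lyapunov analysis in fully-developed model turbulence*, Prog. Theor. Phys. 81 (1989).

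[18] S. Palasek, *Non-uniqueness in the Leray–Hopf class for a dyadic Navier–Stokes model*, arXiv:2407.06179.

[19] S. Palasek, *Finite-time blow-up in an elementary model of the 3D Navier–Stokes equations*, arXiv:2605.13827.

[20] A. N. Tikhonov, *Systems of differential equations containing small parameters in the derivatives*, Mat. Sbornik 31 (1952).
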